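\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[hidelinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\sm{\setminus}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\SW{\mathrm{SW}}
\DeclareMathOperator{\Int}{Int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[An exotic double branched cover of the 4-sphere]{An exotic double branched cover of the 4-sphere, and exotic stabilised surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth torus in the standard 4-sphere whose double branched cover is homeomorphic but not diffeomorphic to $S^2\times S^2$. The cover is symplectic, and the covering involution is anti-symplectic. The gauge theory attached to this torus survives arbitrarily many connected sums. We deduce that, for every $g\ge 1$, an elliptic curve in $S^2\times S^2$ with $g$ trivial handles attached has infinitely many exotic copies, none of which is smoothly a stabilisation. We also give a condition on a single torus with group $\Z$ that would disprove the smooth unknotting conjecture in every positive genus. Our torus satisfies the condition, but we do not show that its group is $\Z$.
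\end{abstract}

\maketitle

\section{Introduction}

This paper is about smoothly embedded, closed, orientable surfaces in $S^4$ and their double branched covers. A surface in $S^4$ is a \emph{$\Z$-surface} if its complement has infinite cyclic fundamental group. Every $\Z$-surface is topologically unknotted. This is due to Freedman and Quinn~\cite{FQ} for spheres, to Conway and Powell~\cite{CP} in genus at least three, and to Conway~\cite{Conway} in genus one and two. The smooth unknotting conjecture predicts that smooth $\Z$-surfaces are smoothly unknotted.

An \emph{exotic copy} of a smooth surface is a smooth surface that is topologically but not smoothly isotopic to it. Since the work of Finashin, Kreck, and Viro~\cite{FKV} on nonorientable surfaces, double branched covers have been the main tool for detecting exotic surfaces in $S^4$. There are two difficulties in the orientable case. For tori, one has to produce an exotic $S^2\times S^2$ with an involution whose quotient is the standard $S^4$. In higher genus, one needs an invariant that is not destroyed by adding handles. We address the first in Section~\ref{intro:cover}, and the second in Sections~\ref{intro:stab} and~\ref{intro:unknot}.

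\subsection{Double branched covers of tori}\label{intro:cover}
Juh\'asz and Powell~\cite{JP} proposed the double branched covers of three families of tori in $S^4$ as candidates for an exotic $S^2\times S^2$. For one family they showed that the Seiberg--Witten invariants are standard. Baykur~\cite{Bay-asph} has since found tori in $S^4$ with aspherical complements whose double branched covers have the homology of $S^2\times S^2$ and nonzero Seiberg--Witten invariants. Small simply connected exotic 4-manifolds of signature zero, including an exotic symplectic $S^2\times S^2$, have recently appeared in~\cite{Bay-small,Pencils}. We show that an exotic $S^2\times S^2$ does occur as the double branched cover of a torus.

\begin{restatable}{thm}{cover}\label{thm:cover}
There is a smooth torus $T\subseteq S^4$ whose double branched cover $X$ is homeomorphic but not diffeomorphic to $S^2\times S^2$. The manifold $X$ has a symplectic form that is reversed by the covering involution.
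\end{restatable}

The proof does not use the papers just cited. We glue $X$ from two copies of the complement of two elliptic curves, one of them nodal, in a bielliptic surface. The gluing is a variant of Gompf's pairwise sum~\cite{Gompf} and of the 4-fold sum of McDuff and Symington~\cite{MS}. We identify the quotient using a geometrically dual sphere, in the spirit of Norman~\cite{Norman}. The fundamental group computation starts from an argument of Nori~\cite{Nori}.

\subsection{Stabilised surfaces}\label{intro:stab}
Let $T_0\subseteq S^4$ be the unknotted torus. The \emph{stabilisation} of a surface $\Sigma$ is $\Sigma\# T_0$. Fintushel and Stern~\cite{FS-surf} introduced rim surgery to construct exotic copies of symplectic surfaces, and Kim~\cite{Kim} and Kim--Ruberman~\cite{KR} extended it to surfaces with finite cyclic group. The invariants behind these results vanish for stabilised surfaces. Moreover, Baykur and Sunukjian~\cite{BS} showed that the resulting exotic surfaces become smoothly isotopic after one stabilisation.

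We use $T$ as a substitute for a trivial handle. Let $\Sigma_0\subseteq \C P^1\times\C P^1=S^2\times S^2$ be a smooth curve of bidegree $(2,2)$. It is a torus, and its complement has fundamental group $\Z/2$.

\begin{restatable}{thm}{stab}\label{thm:stab}
For every $g\ge1$, there are infinitely many smooth surfaces in $S^2\times S^2$ that are topologically isotopic to $\Sigma_0\# gT_0$, and no two of which are related by a diffeomorphism of $S^2\times S^2$. None of them is smoothly isotopic to the stabilisation of any surface.
\end{restatable}

So these surfaces destabilise $g$ times topologically, but not once smoothly. There is no restriction on the parity of $g$, and the ambient manifold and the homology class do not depend on $g$.

\subsection{Smooth unknotting in higher genus}\label{intro:unknot}
The proof of Theorem~\ref{thm:stab} uses only the following property of~$T$.

\begin{defn}\label{def:adm}
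Let $T\subseteq S^4$ be a smooth torus, $X$ its double branched cover, and $\wt T\subseteq X$ the preimage of $T$. We call $T$ \emph{admissible} if $X$ is simply connected and has a symplectic form for which $\wt T$ is Lagrangian, and such that the Lagrangian push-off map $H_1(\wt T)\to H_1(X\sm\wt T)\cong\Z$ is nonzero.
\end{defn}

The last condition says that the Lagrangian framing defect of Fintushel and Stern~\cite{FS-lag} is nonzero. We orient $S^4$ so that $X$ has its symplectic orientation.

\begin{restatable}{thm}{criterion}\label{thm:criterion}
Let $T\subseteq S^4$ be an admissible torus and let $g\ge1$. Then the connected sum $gT$ is not smoothly isotopic to a stabilisation. In particular, an admissible $\Z$-torus would give counterexamples to the smooth unknotting conjecture in every positive genus.
\end{restatable}

\begin{rem}
The torus of Theorem~\ref{thm:cover} is admissible, so its group becomes $\Z/2$ when the square of a meridian is killed. We have not shown that it is a $\Z$-torus, and we do not expect it to be one. This paper therefore does not settle the smooth unknotting conjecture in any genus.
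\end{rem}

\subsection*{Notation}
We write $N(A)$ for an open tubular neighbourhood of $A$, and $E_\Sigma$ for the exterior of a surface $\Sigma$. The connected double cover of $E_\Sigma$ is $\wt E_\Sigma$. The connected sum of $g$ copies of $\Sigma$ is $g\Sigma$. Paths are composed from left to right, and $\cong$ between manifolds means diffeomorphism.

\subsection*{Organisation}
Section~\ref{sec:curves} describes the curves in the bielliptic surface, and Section~\ref{sec:X} constructs $X$ and its involution. In Section~\ref{sec:quotient} we identify the quotient. In Section~\ref{sec:pi1} we compute $\pi_1(X)$ and prove Theorem~\ref{thm:cover}. Section~\ref{sec:framing} shows that $T$ is admissible. We prove Theorem~\ref{thm:criterion} in Section~\ref{sec:embed}, and Theorem~\ref{thm:stab} in Section~\ref{sec:stab}.

\section{Two curves in a bielliptic surface}\label{sec:curves}

Let $\zeta:=e^{2\pi i/3}$, $\cO:=\Z[\zeta]$, and $\theta:=\zeta-\zeta^2=\sqrt{-3}$. Consider the lattice and the affine map
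\[
\Lambda:=\{(z,w)\in\C^2:\theta w\in\cO,\ z+w\in\cO\},\qquad \tau(z,w):=(z+1/3,\zeta w).
\]
The map $\tau$ normalises $\Lambda$, and $\tau^3=(1,0)\in\Lambda$. The group $\Gamma:=\langle\Lambda,\tau\rangle$ acts freely on $\C^2$, because $1/3\notin\theta^{-1}\cO$. So $B:=\C^2/\Gamma$ is a closed, flat K\"ahler surface. Define elements of $\Lambda$ by
\[
x:=(-\zeta/\theta,\zeta/\theta),\qquad y:=(-\zeta^2/\theta,\zeta^2/\theta),\qquad \nu:=(\zeta^2-1,0).
\]
Then $x$, $y$, $\nu$, $\tau^3$ is a basis of $\Lambda$, the elements $\nu$ and $\tau^3$ are central in $\Gamma$, and
\begin{equation}\label{eq:Gamma}
y=(\tau x\tau^{-1})\,\tau^3,\qquad \nu=x\,(\tau x\tau^{-1})\,(\tau^2x\tau^{-2}).
\end{equation}
Hence $x$ and $\tau$ generate $\Gamma$. They translate $z$ in linearly independent directions, so they form a basis of $H_1(B)\cong\Z^2$. In homology, $y=x+3\tau$ and $\nu=3x$.

Put
\[
p_k:=z+\zeta^{-k}w-k/3\quad\text{for } k=0,1,2,\qquad p_3:=\theta w,
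\]
and let $\cL_k$ be the family of parallel complex lines on which $p_k$ takes a value in $\cO$. The lattice $\Lambda$ acts transitively on each family. The map $\tau$ preserves $\cL_3$ and permutes the others by $\cL_0\to\cL_1\to\cL_2\to\cL_0$. The linear part of $(p_0,p_1)$ maps $\Lambda$ onto $\cO^2$, so
\begin{equation}\label{eq:transitive}
\text{$\Lambda$ acts transitively on $\cL_0\times\cL_1$.}
\end{equation}

The lines $\{p_0=0\}$ and $\{p_3=0\}$ have stabilisers $\langle x,y\rangle$ and $\langle\tau,\nu\rangle$. Their quotients are an immersed torus $C$ and an embedded torus $F$ in $B$. Use the coordinate $\theta w$ to identify $C$ with $\C/\cO$. Setting $z=-w$ in the formulas for $p_k$, we find that $\{p_0=0\}$ meets $\cL_1$, $\cL_2$, and $\cL_3$ over the points
\[
c_1:=\zeta^2/3,\qquad c_2:=\zeta/3,\qquad c_3:=0,
\]
respectively. These are distinct, so no three lines are concurrent. Thus $C$ has one double point $n$, with preimages $c_1$ and $c_2$. It meets $F$ in one point $e$, with preimages $c_3\in C$ and a point that we call $c_0\in F$.

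For $i=1,2$, let $b_i$ be the straight path in $C$ from $0$ to the number $c_i$ above. Lift these paths starting at the origin of $\C^2$. Then $\tau$ sends the endpoint of the lift of $b_2$ to that of $b_1$. Hence
\begin{equation}\label{eq:triangle}
b_1b_2^{-1}=\tau\in\pi_1(B,e)=\Gamma.
\end{equation}

Let $U\subseteq\C^2$ be the complement of all the lines. By a \emph{meridian} in $\pi_1(U)$ we mean a small circle around a line, with either orientation, joined to the basepoint by an arbitrary path. The meridians generate $\pi_1(U)$. The \emph{face} of a line is the part of the boundary of its tubular neighbourhood that lies outside the tubular neighbourhoods of the other lines.

\begin{lem}\label{lem:meridians}
\leavevmode
\begin{enumerate}[font=\normalfont,label=(\roman*)]
\item Meridians of lines from different families commute in $\pi_1(U)$.
\item Suppose that the basepoint lies in the face of a line of $\cL_i$, and let $j\ne i$. Then every meridian of a line of $\cL_j$ is represented by a meridian that lies in this face, together with its path.
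\end{enumerate}
\end{lem}

\begin{proof}
The map $p_j\colon U\to\C\sm\cO$ is a surjective submersion with connected fibres. It is a fibre bundle away from a discrete, $\cO$-periodic set, namely the values of $p_j$ at the crossings of the other three families. A small loop around a point of this set lifts to a null-homotopic loop in $U$. So the homotopy sequence of the bundle shows that $\ker(p_j)_*$ is the image of the fundamental group of any regular fibre, joined to the basepoint by any path.

Let $\ell\in\cL_j$. A regular fibre can be chosen inside a tubular neighbourhood of $\ell$. The intersection of this neighbourhood with $U$ is the product of a punctured line and a punctured disc, so the meridian of $\ell$ is central in its fundamental group. Therefore $\ker(p_j)_*$ commutes with every meridian of $\cL_j$. The meridians of the other families lie in this kernel, which proves (i).

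For (ii), take a meridian of $\ell$ with path $\gamma$. We can assume that its circle lies in the given face, near the point where the two lines cross. The map $p_j$ is $\pi_1$-surjective on the face. So there is a path $\gamma'$ in the face, with the same endpoints as $\gamma$, such that $\gamma'\gamma^{-1}\in\ker(p_j)_*$. The paths $\gamma$ and $\gamma'$ then give the same meridian.
\end{proof}

\section{The symplectic manifold and its involution}\label{sec:X}

Let $\omega$ be the K\"ahler form of $B$. After a small isotopy of $C\cup F$, we can assume that the two crossings are $\omega$-orthogonal~\cite[Lemma~2.3]{Gompf}. Choose Darboux coordinates $(u_1,u_2)\in\C^2$ near $e$ and near $n$, such that the branches through $c_0$ and $c_2$ are $\{u_1=0\}$, and the branches through $c_3$ and $c_1$ are $\{u_2=0\}$. This also gives a complex coordinate on the curve near each $c_i$.

By the symplectic neighbourhood theorem, the curves extend to symplectic immersions of $C\times D$ and $F\times D$ with product forms, where $D\subseteq\C$ is a small disc. These can be chosen to agree with the Darboux coordinates near the crossings, and to induce any given homotopy classes of framings. The framing of $C$ is arbitrary. We will choose that of $F$ in Lemma~\ref{lem:BF}.

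Choose area-reversing involutions $r$ of $C$ and of $F$ that act on fundamental groups by
\begin{equation}\label{eq:r}
x\mapsto x,\quad y\mapsto y^{-1}x^{39},\qquad\text{and}\qquad \tau\mapsto\tau,\quad \nu\mapsto\nu^{-1}\tau,
\end{equation}
and that have the following properties.
\begin{enumerate}[label=(\alph*)]
\item Each involution has one circle of fixed points, and its quotient is a M\"obius band.
\item They fix $c_0$ and $c_2$, exchange $c_1$ and $c_3$, and are complex conjugation in the coordinates near these points.
\item In $C$, we have $r(b_1)\simeq b_1^{-1}$ and $r(b_2)\simeq b_1^{-1}b_2$ relative to endpoints.
\end{enumerate}
These exist for the following reason. The off-diagonal entries in~\eqref{eq:r} are odd, so both matrices are conjugate in $GL_2(\Z)$ to the one that exchanges the two coordinates. Transport the corresponding reflection of $\R^2/\Z^2$ by a suitable orientation-preserving diffeomorphism. For $C$, choose this to take an invariant disc to a disc containing $b_1\cup b_2$, with the marked points placed as in (b). Moser's argument makes the diffeomorphism area-preserving and standard near the marked points.

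The fixed circles represent $x$ and $\tau$. The primitive classes negated by $r$ are
\begin{equation}\label{eq:a}
a_C:=2y-39x=-37x+6\tau,\qquad a_F:=2\nu-\tau=6x-\tau.
\end{equation}
They form a basis of $H_1(B)$.

Fix a small $\varepsilon>0$, and let $Z$ be the complement in $B$ of the open $\varepsilon$-disc bundles of $C$ and $F$. This is a manifold with corners. Its faces are $P_C\times S^1$ and $P_F\times S^1$, where $P_C$ and $P_F$ are $C$ and $F$ with the $\varepsilon$-discs around the $c_i$ removed. It has one corner torus at $e$ and one at $n$. The meridian of $C$ bounds a copy of $P_F$, and then $P_C$ shows that the meridian of $F$ is also null-homologous. So $H_1(Z)\cong H_1(B)$.

For $u\in D$, put $h:=(|u|^2-\varepsilon^2)/2$ and $\vartheta:=\arg u$. Near a face $P\times S^1$ we have $\omega=\omega_P+dh\wedge d\vartheta$, and $Z=\{h\ge0\}$. Let $Z'$ be a second copy of $Z$, with the form $-\omega$. We use a prime for the copy in $Z'$ of a point or path in $Z$.

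\begin{defn}
Let $X$ be obtained from $Z\sqcup Z'$ by identifying $(p,\vartheta)$ with $(r(p),\vartheta)'$ on both faces. Let $\iota\colon X\to X$ be the involution that exchanges $Z$ and $Z'$.
\end{defn}

\begin{lem}\label{lem:X}
The space $X$ is a closed symplectic 4-manifold, and $\iota$ is anti-symplectic. The fixed set $\wt T$ of $\iota$ is a torus.
\end{lem}

\begin{proof}
Away from the corners, we glue using $(p,h,\vartheta)\mapsto(r(p),-h,\vartheta)'$, which pulls $-\omega$ back to $\omega$. All four corner tori are identified with one another. Near each of them we have coordinates $(h_1,\vartheta_1,h_2,\vartheta_2)$ with $h_1,h_2\ge0$. Map these four regions to the quadrants of $(\R\times S^1)^2$, with coordinates $(H_1,\Theta_1,H_2,\Theta_2)$, as follows:
\begin{equation}\label{eq:chart}
\begin{aligned}
e&\colon\ (h_1,\vartheta_1,h_2,\vartheta_2), &\qquad e'&\colon\ (-h_1,\vartheta_1,h_2,-\vartheta_2),\\
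n'&\colon\ (h_1,-\vartheta_1,-h_2,\vartheta_2), &\qquad n&\colon\ (-h_1,-\vartheta_1,-h_2,-\vartheta_2).
\end{aligned}
\end{equation}
By (b), the gluing along $\{h_1=0\}$ pairs $e$ with $e'$ and $n$ with $n'$, and negates $\vartheta_2$. The gluing along $\{h_2=0\}$ pairs $e$ with $n'$ and $n$ with $e'$, and negates $\vartheta_1$. So the maps~\eqref{eq:chart} fit together to give a chart of $X$. In this chart the form is $dH_1\wedge d\Theta_1+dH_2\wedge d\Theta_2$, and
\[
\iota(H_1,\Theta_1,H_2,\Theta_2)=(-H_1,\Theta_1,H_2,-\Theta_2).
\]

Let $S$ be the union of $P_F$ and $P_C$ along the circles around $c_0$ and $c_2$. It has genus two and two boundary components, and it carries the involution $r$. Along $\{H_1=0\}$, the two faces join up to form a hypersurface $S\times S^1$ in $X$, where we reverse the circle factor over $P_C$. The involution $\iota$ acts on it by $r\times\mathrm{Id}$ and exchanges its two sides. The fixed arcs of $r$ in $P_F$ and $P_C$ form a single circle $J\subseteq S$. Hence $\wt T=J\times S^1$.
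\end{proof}

\section{The quotient is the standard 4-sphere}\label{sec:quotient}

Let $B_F$ be the result of removing a neighbourhood of $F$ from $B$ and gluing in $T^2\times D^2$, so that the framed push-off of $a_F$ bounds a meridional disc.

\begin{lem}\label{lem:BF}
For a suitable framing of $F$, we have $B_F\cong S^1\times S^3$, and $a_C$ generates $\pi_1(B_F)$.
\end{lem}

\begin{proof}
The torus $\C/\cO$ acts on $B$ by translating $z$. The orbit space is a 2-sphere with three cone points of order three, and $F$ is one of the exceptional orbits. The boundary of $N(F)$ projects to a circle around a cone point. Under this projection, the meridian of $F$ has degree three, and a push-off of $a_F=2\nu-\tau$ has degree prime to three. Changing the framing adds an arbitrary multiple of the meridian to the push-off. So we can choose the framing to make the degree $\pm1$.

The torus fibration then extends over the new $T^2\times D^2$ as a product. This leaves two exceptional fibres, and so $B_F$ is the union of two copies of $T^2\times D^2$ along their boundaries. Since $C\cdot F=1$, the meridian of $F$ is null-homologous in $B\sm F$. By~\eqref{eq:a}, the group $H_1(B_F)\cong H_1(B)/\langle a_F\rangle$ is infinite cyclic and is generated by $a_C$. It follows that the meridians of the two copies of $T^2\times D^2$ extend to a basis of $H_1(T^3)$. Hence $B_F\cong S^1\times S^3$.
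\end{proof}

We use this framing from now on.

\begin{prop}\label{prop:S4}
The quotient $Y:=X/\iota$ is diffeomorphic to $S^4$.
\end{prop}

\begin{proof}
We first write $Y$ as a surgery on $B\#(S^1\times S^3)$. Choose small constants $0<\eta<c$. Let $S_0$ be $S$ with the collars $\{h_1<c\}$ of its two boundary components removed. Then $S_0\times[-\eta,\eta]\times S^1$ is embedded in $X$. Its image in $Y$ is $H\times S^1$, where
\[
H:=(S_0\times[-\eta,\eta])/(p,h)\sim(r(p),-h).
\]
The surface $S_0/r$ is the boundary sum of two M\"obius bands with an open disc removed, and $H$ is its orientable thickening. So $H$ is a handlebody of genus three. Its boundary $\wh S$ is $S_0$ with an annulus joining the two boundary components.

Cut $S_0/r$ to a disc along three disjoint arcs: a cocore of each M\"obius band, and an arc in $P_C/r$ joining the two boundary components. The thickenings of these arcs form a complete system of meridional discs of $H$. Their boundaries are a curve in $P_F$ representing $a_F$, a curve in $P_C$ representing $a_C$, and a curve $b$ that runs once over the annulus.

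Put $B^+:=(Y\sm\Int(H\times S^1))\cup(\wh S\times D^2)$. In the chart~\eqref{eq:chart}, the manifold $Y$ is a quotient of $\{H_1\ge0\}$, and $H\times S^1$ is the image of
\[
\{H_1\le\eta\}\ \cup\ \{H_1\ge c,\ |H_2|\le\eta\}.
\]
The circle factor is $\Theta_1$ on the first set and $\Theta_2$ on the second. Consider $T^2\times I=\{\eta\le H_1\le c,\ H_2=0\}$. In $B^+$, its ends are capped by solid tori with meridians $\Theta_1$ and $\Theta_2$, which gives a 3-sphere. The exterior of $H\times S^1$, cut along this $T^2\times I$, is a copy of $Z$ with its corners truncated. Gluing in $\wh S\times D^2$ restores the neighbourhoods of $C$ and $F$ away from the crossings. So $B^+$ cut along the 3-sphere is $B$ minus two balls, centred at $e$ and $n$. Thus
\[
B^+\cong B\#(S^1\times S^3).
\]
Outside the two balls, $\wh S$ agrees with $C\cup F$ as a framed surface. The curve $b$ crosses the 3-sphere once.

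We recover $Y$ from $B^+$ by replacing $\wh S\times D^2$ with $H\times S^1$. Decompose $H$ as $\wh S\times I$ with three 2-handles and one 3-handle attached. This shows that the replacement can be done in two steps. First we surger $B^+$ along the loops $a_F$, $a_C$, and $b$. This gives a 4-manifold $W$, and compresses $\wh S$ to a framed 2-sphere $G\subseteq W$. Then we surger $W$ along $G$.

Let $F_1:=F\times\{u\}$ be a parallel copy of $F$ that misses the two balls and the three loops. It meets $\wh S$ transversely in one point, which lies on $C$. The surgery on $a_F$ compresses all parallel copies of $F$ at once. So it turns $F_1$ into a framed 2-sphere $G_1\subseteq W$ that meets $G$ transversely in one point. A neighbourhood of $G\cup G_1$ is a punctured $S^2\times S^2$, and hence the surgeries on $G$ and on $G_1$ give diffeomorphic manifolds.

Surgery on $a_F$ followed by surgery on $G_1$ is the torus surgery that defines $B_F$. Therefore $Y$ is diffeomorphic to $B_F\#(S^1\times S^3)$ surgered along $b$ and $a_C$. The surgery on $b$ removes the $S^1\times S^3$ summand. By Lemma~\ref{lem:BF}, what remains is surgery on $S^1\times S^3$ along a generator of its fundamental group. This gives $S^4$ for either framing.
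\end{proof}

Let $T\subseteq Y\cong S^4$ be the image of $\wt T$. Then $X$ is the double cover of $S^4$ branched along $T$.

\section{The branched cover is an exotic \texorpdfstring{$S^2\times S^2$}{S2 x S2}}\label{sec:pi1}

Let $q\in X$ be the origin of the chart~\eqref{eq:chart}. It has two preimages $q_e$ and $q_n$ in $Z$. In the faces, $q_e$ corresponds to points $q_0$ and $q_3$ near $c_0$ and $c_3$, while $q_n$ corresponds to points $q_1$ and $q_2$ near $c_1$ and $c_2$. We also write $r$ for the involution $r\times\mathrm{Id}$ of the faces. It fixes $q_0$ and $q_2$, and exchanges $q_1$ and $q_3$.

A path in $Z$ with endpoints in $\{q_e,q_n\}$ is a loop in $X$. These loops and their copies in $Z'$ generate $\pi_1(X,q)$. If such a path $\alpha$ lies in a face, then
\begin{equation}\label{eq:glue}
\alpha'=r(\alpha)\in\pi_1(X,q).
\end{equation}
For $i=1,2$, choose a path $\beta_i$ in $P_C\times S^1$ from $q_3$ to $q_i$ whose projection is homotopic in $C$ to $b_i$. Put $\sigma:=\beta_1$. Then $\pi_1(X,q)$ is generated by $\sigma$, $\sigma'$, and the images of $\pi_1(Z,q_e)$ and $\pi_1(Z',q_e')$.

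We will show that $\pi_1(X)$ is both solvable and perfect. The first step is to carry a meridian once around the corner torus.

\begin{lem}\label{lem:m}
Let $m\in\pi_1(X,q)$ be the $\Theta_2$-circle. Then $\langle m\rangle$ is a normal subgroup, and it contains all the meridians of $C$ and $F$ in both $Z$ and $Z'$.
\end{lem}

\begin{proof}
Lift $q_e$ to the corner of $U$ at the origin, and lift $q_n$ to the end of the lift of $\beta_1$. Let $M_j(e)$ and $M_j(n)$ be the subsets of $\pi_1(X,q)$ given by the meridians of $\cL_j$ based at these two points. In $P_C\times S^1$, call a based loop \emph{of type $j$} if it is conjugate to the boundary circle of $P_C$ around $c_j$, with either orientation.

The faces through the lifts of $q_3$ and $q_1$ belong to a line of $\cL_0$. The face through the lift of $q_2$ belongs to the image of this line under $\tau$. So, by Lemma~\ref{lem:meridians}(ii), the loops of each type give exactly the following sets.
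\[
\begin{array}{c|ccc}
\text{basepoint} & \text{type }1 & \text{type }2 & \text{type }3\\ \hline
q_3 & M_1(e) & M_2(e) & M_3(e)\\
q_1 & M_1(n) & M_2(n) & M_3(n)\\
q_2 & M_2(n) & M_0(n) & M_3(n)
\end{array}
\]
The involution $r$ exchanges the types $1$ and $3$ and the basepoints $q_1$ and $q_3$, and it preserves type $2$ and $q_2$. Three applications of~\eqref{eq:glue} give
\[
M_1(e)=M_3(n)'=M_2(n)=M_2(e)'.
\]

Now we use the other face. The boundary of $P_F$ represents $m^{\pm1}\in M_0(e)$. Let $\gamma$ be a loop in $P_F$ that represents $\tau^2\nu\in\pi_1(F)$. Then $\gamma m\gamma^{-1}\in M_2(e)$. By~\eqref{eq:r}, the loop $r(\gamma)$ represents $\tau^3\nu^{-1}\in\Lambda$. Hence $(\gamma m\gamma^{-1})'=r(\gamma m\gamma^{-1})$ lies in $M_0(e)$. We conclude that $M_0(e)$ and $M_1(e)$ have an element $u$ in common.

Say that $u$ is a meridian of $\ell_0\in\cL_0$ and also of $\ell_1\in\cL_1$. By Lemma~\ref{lem:meridians}(i), it is central in the image of $\pi_1(U)$. So every meridian of $\ell_0$ or $\ell_1$ equals $u^{\pm1}$. Conjugating by lifts of elements of $\Lambda$ and using~\eqref{eq:transitive}, we see that any meridian of $\cL_0$ agrees with any meridian of $\cL_1$, up to inversion. Conjugating by a lift of $\tau$ gives the same for $\cL_1$ and $\cL_2$. Thus
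\[
M_0(e)=M_1(e)=M_2(e)=\{m^{\pm1}\},
\]
and the image of $\pi_1(Z,q_e)$ normalises $\langle m\rangle$.

The path $\sigma$ conjugates the circle fibre of $P_C\times S^1$ at $q_1$ to the one at $q_3$. Both are $m^{\pm1}$ by~\eqref{eq:chart}, so $\sigma$ normalises $\langle m\rangle$. Since $\iota(m)=m^{-1}$, the primed generators do too. Finally, the meridian of $F$ at $q_e$ is the $\Theta_1$-circle, which is also a meridian of $C$ at $q_n$. So it lies in $\langle m\rangle$.
\end{proof}

\begin{prop}\label{prop:pi1}
The manifold $X$ is simply connected.
\end{prop}

\begin{proof}
Let $\Pi:=\pi_1(X,q)/\langle m\rangle$. By Lemma~\ref{lem:m}, the maps from $\pi_1(Z,q_e)$ and $\pi_1(Z',q_e')$ to $\Pi$ factor through $\Gamma$. For $\gamma\in\Gamma$, we write $\gamma$ and $\gamma'$ for its two images, and we put $\gamma_*:=\sigma\gamma'\sigma^{-1}$.

Property (c) and~\eqref{eq:glue} give $\sigma'=\sigma^{-1}$ and $\beta_2'=\sigma^{-1}\beta_2$ in $\Pi$. By~\eqref{eq:triangle}, we have $\tau=\sigma\beta_2^{-1}$. So $\tau'=\sigma^{-1}\beta_2^{-1}\sigma$, and
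\begin{equation}\label{eq:R1}
\tau_*=\beta_2^{-1}=\sigma^{-1}\tau .
\end{equation}
A loop in $P_C\times S^1$ at $q_3$ representing $\gamma\in\pi_1(C)$ is sent by $r$ to the loop $\sigma^{-1}r(\gamma)\sigma$ at $q_1$. Hence $\gamma_*=r(\gamma)$, that is,
\begin{equation}\label{eq:R2}
x_*=x,\qquad y_*=y^{-1}x^{39}.
\end{equation}
For $\gamma\in\pi_1(F)$, we have $\gamma=r(\gamma)'$, which gives
\begin{equation}\label{eq:R3}
\sigma\tau\sigma^{-1}=\tau_*,\qquad \sigma\nu\sigma^{-1}=\nu_*^{-1}\tau_*.
\end{equation}
In particular, $\Pi$ is generated by $x$, $\tau$, and $\sigma$, and also by $x$, $\tau$, and $\tau_*$.

In the abelianisation of $\Pi$, these relations say that $\sigma=0$ and $a_C=a_F=0$. So $\Pi$ is perfect, by~\eqref{eq:a}. As $m$ is null-homologous in $Z$, the group $\pi_1(X)$ is perfect as well. It remains to prove that $\Pi$ is solvable.

Equations~\eqref{eq:R1} and~\eqref{eq:R3} imply that
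\[
\tau\sigma\tau^{-1}=\sigma^2,\qquad\text{and hence}\qquad \tau_*^3=\sigma\tau^3\sigma^{-1}=\sigma^{-7}\tau^3.
\]
Both $\tau^3$ and $\tau_*^3$ commute with $x=x_*$, and so $\sigma^7$ does too. Let $A$ be the increasing union of the cyclic groups $\langle\tau^{-3k}\sigma^7\tau^{3k}\rangle$ for $k\ge0$. It is abelian, it is normalised by $\tau$, and it commutes with $\sigma$ and $x$. So $A$ is normal in $\Pi$. In $\Pi/A$, the element $\tau^3=\tau_*^3$ is central. It therefore suffices to prove that $\overline\Pi:=\Pi/\langle A,\tau^3\rangle$ is solvable.

We now work in $\overline\Pi$. By~\eqref{eq:Gamma}, we have $y=\tau x\tau^{-1}$ and $y_*=\tau_*x\tau_*^{-1}$. Then~\eqref{eq:R1} gives $\sigma y_*\sigma^{-1}=y$. Define
\[
\mathsf N(v):=v\,(\tau v\tau^{-1})(\tau^2v\tau^{-2}),\qquad \mathsf N_*(v):=v\,(\tau_* v\tau_*^{-1})(\tau_*^2v\tau_*^{-2}).
\]
These are homomorphisms on the images of $\Lambda$ and $\Lambda_*$, respectively. We have $\mathsf N(x)=\mathsf N(y)=\nu$ and $\mathsf N_*(x)=\mathsf N_*(y_*)=\nu_*$. By~\eqref{eq:R2}, it follows that $\mathsf N(y_*)=\nu^{38}$ and $\mathsf N_*(y)=\nu_*^{38}$. Conjugation by $\sigma$ takes $\tau$ to $\tau_*$ and $y_*$ to $y$, so it takes $\mathsf N(y_*)$ to $\mathsf N_*(y)$. Using~\eqref{eq:R3}, we obtain
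\[
\nu_*^{38}=\sigma\nu^{38}\sigma^{-1}=\nu_*^{-38}\tau_*^{38}.
\]
Thus $\tau_*^{38}=\nu_*^{76}$ commutes with $x$. Since $\tau_*^3=1$, so does $\tau_*$. Then $y_*=x$, and~\eqref{eq:R2} becomes $\tau x\tau^{-1}=x^{38}$. As $\tau$ has finite order, $\langle x\rangle$ is normal in $\overline\Pi$. The quotient $\overline\Pi/\langle x\rangle$ is a quotient of the solvable group $\langle\tau,\sigma\mid\tau\sigma\tau^{-1}=\sigma^2\rangle$. Hence $\overline\Pi$ is solvable.
\end{proof}

We can now prove our first theorem.

\cover*

\begin{proof}
Take $T$ and $X$ as above. A double cover of $S^4$ branched along a torus is spin, and has Euler characteristic four and signature zero. So $X$ is homeomorphic to $S^2\times S^2$, by Proposition~\ref{prop:pi1} and Freedman's classification~\cite{FQ}.

Choose a real number $u>\varepsilon$ in $D$. Take the parts of the parallel curves $C\times\{u\}$ and $F\times\{u\}$ that lie in $Z$, together with their copies in $Z'$. In the chart~\eqref{eq:chart}, they form the four annuli $\{H_i=\pm h(u),\ \Theta_i=0\}$ for $i=1,2$. So they fit together to give a closed, immersed symplectic surface $R$ in $X$, with only positive double points. It has the nowhere vanishing normal field $\partial/\partial h$, and $\chi(R)=2\chi(P_C)+2\chi(P_F)=-8$. Hence
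\[
[R]^2\ge0,\qquad \omega\cdot[R]>0,\qquad c_1(X)\cdot[R]=-8.
\]
Every symplectic form on $S^2\times S^2$ is symplectomorphic to a product form~\cite{LM}. For a product form, $c_1$ is positive on every class with nonnegative square and positive area. So $X\not\cong S^2\times S^2$.
\end{proof}

\section{The Lagrangian framing}\label{sec:framing}

\begin{prop}\label{prop:admissible}
The torus $T$ is admissible.
\end{prop}

\begin{proof}
Near $\wt T=J\times S^1$, the symplectic form is a product of area forms on $S$ and on $[-\eta,\eta]\times S^1$. So $\wt T$ is Lagrangian, and a parallel copy $J^+$ of $J$ in $S$ is a Lagrangian push-off. Let $\xi\colon H_1(S^4\sm T)\to\Z$ be the linking number with $T$. It suffices to show that $\xi(J^+)\ne0$.

On the image of the interior of $Z$, the map $\xi$ factors through $H_1(Z)\cong H_1(B)$. Let $\kappa_C$ and $\kappa_F$ be the cores of the two M\"obius bands in $S/r$. They are doubly covered by curves parallel to the fixed circles in $C$ and $F$. Hence $2\xi(\kappa_C)=\pm\xi(x)$ and $2\xi(\kappa_F)=\pm\xi(\tau)$. The loop $\kappa_C$ does not lift to a loop in $X$, so $\xi(\kappa_C)$ is odd. In particular, $\xi(x)\ne0$.

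In $(S/r)\sm J$, the image of $J^+$ is homologous to $\pm2\kappa_C\pm2\kappa_F$ plus the other boundary component of $S/r$. The latter is a meridian of $F$, which is null-homologous in $Z$. Therefore
\[
\xi(J^+)=\pm\xi(x)\pm\xi(\tau).
\]
If this were zero, then $\xi(a_F)=6\xi(x)-\xi(\tau)$ would be $5\xi(x)$ or $7\xi(x)$. But $a_F$ bounds a meridional disc of $H$ that meets $J$ twice, so $|\xi(a_F)|\le2$. This is a contradiction.
\end{proof}

The framing condition lets us replace the null-homologous Lagrangian torus by a symplectic one, in such a way that the old meridian becomes a longitude.

\begin{lem}\label{lem:fill}
Let $T$ be an admissible torus, and let $\wt\mu\subseteq\partial\wt E_T$ be a meridian of $\wt T$. Then $\wt E_T$ is the exterior of a framed symplectic torus $L$ in a closed symplectic 4-manifold $X_0$, and $\wt\mu$ is the push-off of a primitive curve on $L$.
\end{lem}

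\begin{proof}
Choose Weinstein coordinates $(s_1,s_2,v_1,v_2)\in(\R/\Z)^2\times D^2$ around $\wt T$, in which the symplectic form is $\omega=dv_1\wedge ds_1+dv_2\wedge ds_2$. Let $\phi\in\R/\Z$ be the angular coordinate of $(v_1,v_2)$. After a linear change of coordinates, the push-off of the $s_2$-circle is null-homologous in $\wt E_T$, and that of the $s_1$-circle is homologous to $k\wt\mu$ for some $k\ne0$.

Put $\alpha:=ds_1+k^{-1}d\phi$. By duality, the kernel of $H_2(\partial\wt E_T;\R)\to H_2(\wt E_T;\R)$ is generated by the torus spanned by the null-homologous directions. The form $\alpha$ vanishes on this torus. So $\alpha\wedge ds_2$ extends from a collar of the boundary to a closed 2-form $\lambda$ on $\wt E_T$. For small $\delta>0$, the form $\omega+\delta\lambda$ is symplectic on $\wt E_T$. On the collar $T^2\times A$, where $A$ is an annulus, it equals
\[
\delta\,(\alpha+\delta^{-1}dv_2)\wedge(ds_2-\delta^{-1}dv_1)+\beta,\qquad\text{where } \beta:=\delta^{-1}dv_2\wedge dv_1-k^{-1}dv_1\wedge d\phi .
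\]
Nondegeneracy implies that $\beta$ is an area form on $A$.

Let $\wt A$ be the $|k|$-fold cover of $A$. On $T^2\times\wt A$, we have the circle-valued coordinates
\[
t_1:=s_1+\phi/k+v_2/\delta,\qquad t_2:=s_2-v_1/\delta.
\]
In these, the form is the product $\delta\,dt_1\wedge dt_2+\beta$. The deck group $\Z/k$ rotates $\wt A$ and translates $t_1$ by $1/k$. Cap off the inner boundary of $\wt A$ with a disc, and extend $\beta$ over it as a $\Z/k$-invariant area form. The action on $T^2\times D^2$ is free, and we glue in the quotient to obtain $X_0$.

The core $L:=(T^2\times\{0\})/(\Z/k)$ is symplectic and has self-intersection zero. The coordinate $t_1$ changes by $1/k$ along $\wt\mu$, and $t_2$ returns to its initial value. So $\wt\mu$ projects to a primitive class in $H_1(L)$, and it is a push-off for a suitable framing.
\end{proof}

\section{Exteriors of connected sums}\label{sec:embed}

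We use the following results. In each of them, $M$ is a closed, oriented, simply connected smooth 4-manifold with $b_2^+(M)>1$, and we regard its Seiberg--Witten invariant as an element $\SW_M\in\Z[H_2(M)]$.
\begin{enumerate}[label=(SW\arabic*)]
\item\label{sw:taubes} If $M$ is symplectic, then $\SW_M\ne0$; see Taubes~\cite{Taubes}.
\item\label{sw:sphere} If $M$ contains a smoothly embedded, homologically nontrivial sphere of self-intersection zero, then $\SW_M=0$; see Fintushel--Stern~\cite{FS-imm}.
\item\label{sw:knot} Let $R\subseteq M$ be a torus of self-intersection zero with simply connected complement. Let $M_K$ be obtained by replacing $N(R)$ with $S^1\times E_K$, where $E_K$ is the exterior of a knot $K\subseteq S^3$, so that the longitude of $K$ is glued to the meridian of $R$. Then $\SW_{M_K}=\SW_M\cdot\Delta_K(t^2)$, where $t=[R]$; see Fintushel--Stern~\cite{FS-knot} and~\cite[Lecture~3]{FS-six}.
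\end{enumerate}

Let $T$ be an admissible torus, and put $\Sigma_g:=\Sigma_0\# gT\subseteq S^2\times S^2$. The group of $\Sigma_0$ is abelian~\cite{Nori}, and hence is $\Z/2$. Since $X$ is simply connected, the quotient of $\pi_1(E_T)$ by the square of a meridian is $\Z/2$. So $\Sigma_g$ has group $\Z/2$ by the Seifert--van Kampen theorem, and $\wt E_{\Sigma_g}$ is simply connected.

\begin{prop}\label{prop:embed}
For every $g\ge1$, there is a closed, simply connected symplectic 4-manifold $M=\wt E_{\Sigma_g}\cup Q$ with $b_2^+(M)>1$, where $Q$ is simply connected and the union is along the boundary.
\end{prop}

\begin{proof}
The double cover of $S^2\times S^2$ branched along $\Sigma_0$ is a del Pezzo surface of degree four, in which the preimage of $\Sigma_0$ is anticanonical. Blowing up four suitable points on this curve turns it into a fibre $\Phi$ of the elliptic surface $E(1)$. Thus $E^\circ:=E(1)\sm N(\Phi)$ is obtained from $\wt E_{\Sigma_0}$ by attaching four 2-handles along meridians. Recall that $E^\circ$ is simply connected, and that every orientation-preserving diffeomorphism of $\partial E^\circ$ extends over it; see Matumoto~\cite{Matumoto} and~\cite[Section~8.3]{GS}.

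In $S^1\times S^2$, take circles $\gamma_i:=S^1\times\{z_i\}$ for distinct points $z_0,\dots,z_g$. For $i=1,\dots,g$, join $\gamma_{i-1}$ to $\gamma_i$ by an arc in $\{1\}\times S^2$, so that the arcs have disjoint interiors. Let $\Omega$ be the union of the circles and the arcs. The fundamental group of $(S^1\times S^2)\sm\Omega$ is generated by a constant section and by loops around the $z_i$. So it is generated by the classes of finitely many sections $\rho_j$ of $S^1\times S^2\to S^1$, which we take to be disjoint.

The tori $S^1\times\gamma_i$ and $S^1\times\rho_j$ are disjoint and symplectic in $S^1\times S^1\times S^2$ with a product form. Remove their tubular neighbourhoods, and fill in the boundary components as follows.
\begin{itemize}
\item At each $\rho_j$, form the symplectic sum~\cite{Gompf} with $(E(1),\Phi)$.
\item At $\gamma_i$ for $i\ge1$, form the symplectic sum with the pair $(X_0,L)$ of Lemma~\ref{lem:fill}. Choose the gluing so that $\wt\mu$ is identified with the first $S^1$ factor.
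\item At $\gamma_0$, glue in $E^\circ$ so that the meridian of $\Phi$ is identified with the first $S^1$ factor.
\end{itemize}
By the extension property of $E^\circ$, the last gluing gives the same smooth manifold as a symplectic sum. So the result $M$ is symplectic.

The pieces glued in at the $\gamma_i$ contain $\wt E_{\Sigma_0}$ and $g$ copies of $\wt E_T$. Join them using the products of $S^1$ with neighbourhoods of the $g$ arcs. Each product is a copy of $S^1\times D^2\times I$ whose ends are unions of meridians, and we can keep these ends away from the four 2-handles. This is exactly how exteriors are glued in a connected sum of surfaces, so the union is $\wt E_{\Sigma_g}$.

Its complement $Q$ consists of the product of $S^1$ with the exterior of $\Omega\cup\bigcup_j\rho_j$, a copy of $E^\circ$ for each $\rho_j$, and the four 2-handles turned upside down. The copies of $E^\circ$ kill the $S^1$ factor, the push-offs of the $\rho_j$, and the meridians of the $\rho_j$. Hence $Q$ is simply connected, and so is $M$. Finally, each of the at least three summands contributes $4$ to $\chi(M)+\operatorname{sign}(M)=2+2b_2^+(M)$. So $b_2^+(M)>1$.
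\end{proof}

\begin{lem}\label{lem:nostab}
Let $\Sigma$ be a surface whose exterior has a double cover $\wt E_\Sigma$ that is nontrivial on the meridian. Suppose that $\wt E_\Sigma$ embeds in a closed, simply connected 4-manifold $M$ with $b_2^+(M)>1$ and $\SW_M\ne0$. Then $\Sigma$ is not smoothly isotopic to a stabilisation.
\end{lem}

\begin{proof}
The exterior of $T_0$ contains two embedded spheres of self-intersection zero, whose equivariant intersection number is $1-t$; see~\cite[Section~5]{JP}. They have lifts to $\wt E_{T_0}$ with intersection number $\pm1$. If $\Sigma$ were a stabilisation, these lifts would lie in $M$, contrary to~\ref{sw:sphere}.
\end{proof}

\criterion*

\begin{proof}
We have $\wt E_{gT}\subseteq\wt E_{\Sigma_g}$. So the first claim follows from Proposition~\ref{prop:embed}, \ref{sw:taubes}, and Lemma~\ref{lem:nostab}. If $T$ is a $\Z$-torus, then $gT$ is a $\Z$-surface of genus $g$. It is smoothly knotted, because the unknotted surface of genus $g$ is a stabilisation.
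\end{proof}

\section{Exotic copies of stabilised surfaces}\label{sec:stab}

We first show that summing $\Sigma_0$ with $T$ is topologically the same as stabilising it. Write $S^2=\C\cup\{\infty\}$, and consider the disc
\[
\Delta:=\{(z,w)\in S^2\times D^2:w=z^2\}.
\]
The projection of $\Sigma_0$ to a factor of $S^2\times S^2$ is a double cover with four branch points. Over a disc around a branch value, the pair $(S^2\times S^2,\Sigma_0)$ is diffeomorphic to $(S^2\times D^2,\Delta)$. The complement of $\Delta$ has fundamental group $\Z/2$, generated by a meridian.

We use the following case of the theorem of Conway, Orson, and Powell~\cite{COP}: two locally flat surfaces in $S^4$ of nonorientable genus three, with group $\Z/2$ and the same normal Euler number $\pm2$, are topologically ambiently isotopic.

\begin{prop}\label{prop:top}
Let $T\subseteq S^4$ be a smooth torus with simply connected double branched cover. Then there is a homeomorphism of $S^2\times D^2$ that is the identity on the boundary and takes $\Delta\# T$ to $\Delta\# T_0$.
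\end{prop}

\begin{proof}
Write $S^4=(S^2\times D^2)\cup(D^3\times S^1)$. The diameters of the balls $D^3\times\{w\}$ with endpoints $\pm\sqrt w$ sweep out a M\"obius band $\mathcal M$. The union $P:=\Delta\cup\mathcal M$ is a projective plane with group $\Z/2$ and normal Euler number $\pm2$. By the hypothesis on $T$, the surface $P\# T$ also has group $\Z/2$. So there is an orientation-preserving homeomorphism $f$ of $S^4$ that takes $P\# T$ to $P\# T_0$.

In a closed surface of nonorientable genus three, there is only one isotopy class of simple closed curves with orientable complement~\cite{GM}. We may therefore assume that $f$ preserves $\mathcal M$ and acts on it as an interval bundle map. By the uniqueness of normal bundles~\cite[Section~9.3]{FQ}, we may further assume that $f$ preserves $D^3\times S^1$. We can take its action there to be orthogonal on the fibres, and to cover the identity or complex conjugation on $S^1$.

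The orthogonal complement of $\mathcal M$ is the nonorientable plane bundle over $S^1$, whose gauge group has four components. It follows that there are eight isotopy classes of orientation-preserving bundle maps of this kind. On $S^2\times S^1$, they are represented by the group generated by
\[
\psi_1(z,w):=(-z,w),\qquad\psi_2(z,w):=(\bar z,\bar w),\qquad\psi_3(z,w):=(w/z,w).
\]
The maps $\psi_1$ and $\psi_2$ extend to diffeomorphisms of $(S^2\times D^2,\Delta)$. The map $\psi_3$ is the Gluck twist composed with a constant rotation, so it does not extend to a homeomorphism of $S^2\times D^2$. Since $f|_{S^2\times S^1}$ does extend, we can arrange that it lies in $\langle\psi_1,\psi_2\rangle$.

Compose $f|_{S^2\times D^2}$ with the inverse of the corresponding diffeomorphism of $(S^2\times D^2,\Delta)$. The composite is the identity on the boundary, and it takes $\Delta\# T$ to $\Delta$ with a trivial handle attached. This is isotopic to $\Delta\# T_0$ relative to the boundary.
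\end{proof}

To obtain infinite families, we use Kim's 1-twist rim surgery~\cite{Kim}. Choose a nonseparating curve $\gamma\subseteq T$ with a null-homologous push-off, and let $R\subseteq\Int(E_T)$ be the rim torus over it. For a knot $K\subseteq S^3$, this surgery produces a torus $T_K\subseteq S^4$. Its exterior is obtained from $E_T$ by replacing $N(R)$ with $S^1\times E_K$. The longitude of $K$ is glued to the meridian of $R$, the meridian of $K$ to the meridian $\mu$ of $T$, and the $S^1$ factor to $\gamma\mu$.

\begin{lem}\label{lem:rim}
Let $T$ be admissible. Then the double branched cover of $T_K$ is simply connected, and $\wt E_{T_K}$ is obtained from $\wt E_T$ by knot surgery with $K$ along the preimage $\wt R$ of $R$.
\end{lem}

\begin{proof}
The group of $T_K$ is the pushout of $\pi_1(E_T)$ and $\Z\times\pi_1(E_K)$ over $\langle\mu,\gamma\rangle$. After we kill $\mu^2$, the first group becomes $\Z/2$, and so $\gamma=1$. Then $\mu$ is central in the image of $\pi_1(E_K)$, which is therefore generated by $\mu$. So the quotient is $\Z/2$. This proves the first claim.

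The double cover of $S^1\times E_K$ in question is nontrivial on both the $S^1$ factor and the meridian of $K$. Let $\chi\colon E_K\to S^1$ have degree one on the meridian. The diffeomorphism $(s,p)\mapsto(s\chi(p),p)$ identifies this cover with the one that unwraps only the $S^1$ factor. So the cover is again $S^1\times E_K$, and the longitude of $K$ is glued to the meridian of $\wt R$.
\end{proof}

\stab*

\begin{proof}
Let $T$ be the torus of Theorem~\ref{thm:cover}, which is admissible by Proposition~\ref{prop:admissible}. For a knot $K$, put
\[
\Sigma_{g,K}:=\Sigma_0\# T_K\#(g-1)T.
\]
Move the $g$ summands into $(S^2\times D^2,\Delta)$ one at a time, and apply Proposition~\ref{prop:top} and Lemma~\ref{lem:rim}. Each of the resulting homeomorphisms of $S^2\times S^2$ preserves the orientation and fixes the class of a factor, so it acts trivially on homology. It is therefore topologically isotopic to the identity~\cite{Perron,Quinn}. Hence $\Sigma_{g,K}$ is topologically isotopic to $\Sigma_0\# gT_0$.

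Write $\wt E:=\wt E_{\Sigma_g}$ and $\wt E_K:=\wt E_{\Sigma_{g,K}}$. By Lemma~\ref{lem:rim}, these differ by knot surgery along $\wt R$. We can place $\wt R$ in the middle level of a boundary collar of $\wt E$. Let $Q$ be as in Proposition~\ref{prop:embed}, and let $M'=\wt E\cup Q$ be the closed, oriented manifold given by \emph{any} identification of the boundaries. Then $M'$ is simply connected.

Choose a curve on $\Sigma_g$ that crosses $\gamma$ once, and lift it to $\partial\wt E$. Its product with the collar interval is an annulus that meets $\wt R$ transversely once. One end of the annulus is null-homotopic in $Q$, and the other is null-homotopic in the complement of the collar in $\wt E$. So there is an immersed sphere in $M'$ that meets $\wt R$ exactly once. Thus $[\wt R]\ne0$, and $M'\sm\wt R$ is simply connected. Also $b_2^+(M')=b_2^+(M)$, as the Euler characteristic and signature do not depend on the gluing. So~\ref{sw:knot} applies to $(M',\wt R)$.

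For the original gluing, this shows that $M_K:=\wt E_K\cup Q$ has
\[
\SW_{M_K}=\SW_M\cdot\Delta_K(t^2)\ne0.
\]
By Lemma~\ref{lem:nostab}, the surface $\Sigma_{g,K}$ is not smoothly a stabilisation.

Suppose that a diffeomorphism of $S^2\times S^2$ takes $\Sigma_{g,K}$ to $\Sigma_{g,K'}$. It preserves the orientation, because these surfaces have self-intersection $8$. It lifts to a diffeomorphism $\wt E_K\to\wt E_{K'}$. This expresses $M_{K'}$ as $\wt E_K\cup Q$ for some new gluing, and hence as knot surgery with $K$ on one of the manifolds $M'$. By~\ref{sw:knot}, there is a nontrivial class $t\in H_2(M_{K'})$ such that $\Delta_K(t^2)$ divides $\SW_{M_{K'}}$.

The ring $\Z[H_2(M_{K'})]$ is a unique factorisation domain. So the nonzero element $\SW_{M_{K'}}$ has finitely many divisors up to units, and the number of terms of $\Delta_K$ is bounded by a constant that depends only on $K'$ and $g$. Now let $K$ range over the torus knots $T_{2,2k+1}$ for $k\ge1$, whose Alexander polynomials have $2k+1$ terms. Each of the surfaces $\Sigma_{g,K}$ is then equivalent to only finitely many of the others. So they represent infinitely many diffeomorphism types of pairs.
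\end{proof}

\end{document}
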